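\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Harmonic map flow through stable type II singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boling, Kelleher and Streets proposed to continue harmonic map flow into $S^n$ past its singularities by approximating it with flows in a hemisphere of $S^{n+1}$. We show that this procedure converges for all time on an open set of initial data in every homotopy class of maps $M^m\to S^n$, where $M$ is any closed manifold and $m\ge n\ge 11$ or $m=n\ge 8$. The limit stays in $S^n$, has Lipschitz dependence on the data, and tends to a constant map. Its singularities are of type II, and its tangent flows are cylinders over $x/|x|$. In particular we obtain stable type II blowup with no symmetry assumption. The main ingredient is a rigidity theorem for ancient solutions.
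\end{abstract}

\maketitle

\section{Introduction}

Let $M^m$ be a closed connected Riemannian manifold with $m\ge3$. By a theorem of Chen and Ding \cite{CD}, the harmonic map flow into a round sphere,
\begin{equation}\label{flow}
\del_tu=\Delta u+|\N u|^2u,
\end{equation}
blows up whenever the initial map is homotopically nontrivial and has small energy. Global weak solutions exist \cite{CS}, but they are constructed along subsequences, and weak solutions are in general not unique \cite{Co,GGM}. One would like to know which singularities survive perturbation of the data, and whether the flow can be continued through them in a well posed way.

Boling, Kelleher and Streets \cite{BKS} studied the first question for smooth solitons. For the second they proposed, by analogy with \cite{AG}, a method of \emph{dimensional augmentation}. A map $f:M\to S^n$ has lifts
\[
f^\e=\big(\sqrt{1-\e^2}\,f,\ \e\big),\qquad 0<\e<1,
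\]
to the open upper hemisphere of $S^{n+1}$. A flow starting in an open hemisphere is smooth for all time and converges to a constant \cite[Theorem 1.4]{BKS}, so one may hope to pass a singularity by letting $\e\to0$. It is not clear that a limit exists, or that it takes values in $S^n$. Indeed, it is shown in \cite{BKS} that smooth nonconstant solitons are unstable in the added direction.

Our main result answers both questions on an open set of data in each homotopy class. The singularities which occur are described by the static cones
\[
C_d(x,y)=\Big(\frac{x}{|x|},0\Big),\qquad (x,y)\in\R^d\times\R^{m-d}.
\]
We assume throughout that
\begin{equation}\label{dim}
m\ge n\ge 11\qquad\text{or}\qquad m=n\ge8 .
\end{equation}

\begin{thm}\label{main}
Every homotopy class of maps $M\to S^n$ contains a nonempty open subset $\cU$ of $C^\infty(M,S^n)$ such that the following holds for all $f\in\cU$.
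\begin{enumerate}
\item As $\e\to0$, the flows starting at $f^\e$ converge in $L^2(M)$, locally uniformly in time, to a map $u:M\times[0,\infty)\to S^n$. It solves \eqref{flow}, with $\del_tu,\N^2u\in L^2_{loc}$. It is smooth outside a compact set $\Sigma$ whose time slices have Hausdorff dimension at most $m-n$, and it converges to a constant as $t\to\infty$.
\item Any smooth maps into the open upper hemisphere which converge to $f$ in $C^4$ produce the same limit. If $u'$ is the limit associated with $f'\in\cU$, then
\[
\|u(t)-u'(t)\|_{L^2}\le C(t_1)\|f-f'\|_{L^2}\qquad\text{for }0\le t\le t_1.
\]
\item Every tangent flow at a point of $\Sigma$ is static and, up to orthogonal transformations of source and target, equal to $C_n$ or $C_{n+1}$.
\item If the class is nontrivial, the classical solution starting at $f$ blows up at a time $T<\infty$. At each $(p,T)\in\Sigma$ only $C_n$ occurs, and the singularity is of type II:
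\[
\lim_{t\nearrow T}\,(T-t)|\N u|^2(p,t)=\infty .
\]
\end{enumerate}
\end{thm}

The closest earlier results concern corotational maps $\R^n\to S^n$. For $3\le n\le6$ there is a soliton which is stable under corotational perturbations \cite{BDS,AKS}. For $n\ge7$ there are no smooth corotational solitons \cite{BW}. In that range type II solutions were constructed by Biernat--Seki \cite{BS} and by Ghoul--Ibrahim--Nguyen \cite{GIN}, who also proved stability within the corotational class. Those papers determine blowup rates, which we do not. Theorem \ref{main} removes the symmetry, allows cylindrical tangent flows, and follows the solution past the singular time.

We work with a compact family of entire harmonic maps, called \emph{models} (Definition \ref{model}). They are $O(n)$-equivariant and obey an explicit gradient bound. The analytic core of the paper is the following statement. The class of solutions is made precise in Definition \ref{ancient}.

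\begin{thm}\label{liouville}
There is $\delta=\delta(m,n)>0$ such that every ancient solution in the class $\cA_\delta$, whose members are $\delta$-close to a model at all points and scales, is static and equal to a model.
\end{thm}

It follows that closeness to the models persists for a definite time, however large the gradient is. This closeness implies a Hardy inequality for the potential $|\N u|^2$ with constant less than one, which controls the difference of any two solutions. The same argument gives a general continuation criterion, in the form proposed in \cite{BKS}.

\begin{thm}\label{continue}
Let $u:M\times[0,T)\to S^n$ be a smooth solution, all of whose blowup limits as $t\to T$ are models, in the sense that the sets $\{u(t):t>T-1/i\}$ satisfy Definition \ref{tame}. There is $\eta>0$ such that, for any $t_i\nearrow T$ and $\e_i\searrow0$, the flows starting at $u(t_i)^{\e_i}$ converge on $[0,\eta]$ to an $S^n$-valued solution which does not depend on the two sequences.
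\end{thm}

Several ideas come from other settings. The continuity argument is patterned on Perelman's proof of the canonical neighborhood theorem \cite{Pe}. The improvement of symmetry across scales is in the spirit of Brendle \cite{Br} and of the Liouville theorems for minimal hypersurfaces of Simon--Solomon \cite{SS} and Edelen--Sz\'ekelyhidi \cite{ES}. The use of Hardy's inequality for $x/|x|$ goes back to J\"ager--Kaul \cite{JK}.

The paper is arranged as follows. In \S\ref{s:models} we introduce the models and classify the homogeneous ones. The Hardy inequality and the resulting compactness theory occupy \S\ref{s:hardy}. Theorem \ref{liouville} is proved in \S\ref{s:rigid}, and Theorems \ref{main} and \ref{continue} in \S\ref{s:aug}.

\section{Model solutions}\label{s:models}

This section fixes notation, proves a gradient estimate for equivariant harmonic maps, and collects the properties of models.

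\subsection{Background and notation}
Maps take values in $S^{n+1}\subset\R^{n+2}$ and are differentiated as vector valued functions. We identify $S^n$ with the equator $\{u^{n+2}=0\}$ and write $P_u=|\N u|^2$. A \emph{strong solution} of \eqref{flow} is one with $\del_tu,\N^2u\in L^2_{loc}$. The monotonicity formula \cite{St,Ha} holds for strong solutions, since its proof only pairs the equation with first derivatives of $u$.

A function $W\ge0$ is \emph{$(\kappa,K)$-subcritical}, where $\kappa<1$, if
\[
\int W\zeta^2\le\kappa\int|\N\zeta|^2+K\int\zeta^2
\]
for all compactly supported $\zeta\in W^{1,2}$.

\begin{lemma}\label{energy}
Suppose that $W$ is $(\kappa,K)$-subcritical at each time, that $\del_th,\N^2h\in L^2_{loc}$, and that $\ip{\del_th-\Delta h,h}\le W|h|^2$. Then for any cutoff function $\zeta$ on spacetime,
\[
\frac{d}{dt}\int\zeta^2|h|^2+c\int\zeta^2\big(|\N h|^2+W|h|^2\big)\le C\int\big(|\N\zeta|^2+|\zeta\del_t\zeta|+K\zeta^2\big)|h|^2,
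\]
where $c,C>0$ depend only on $\kappa$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\frac12\frac{d}{dt}\int\zeta^2|h|^2\le\int-|\N(\zeta h)|^2+W|\zeta h|^2+\big(|\N\zeta|^2+\zeta\del_t\zeta\big)|h|^2 .
\]
Apply subcriticality to $|\zeta h|$ and use $\kappa<1$.
\end{proof}

If $u,u'$ are solutions and $h=u-u'$, then $|u|=|u'|=1$ gives
\begin{equation}\label{diff}
\ip{\del_th-\Delta h,h}=\tfrac12(P_u+P_{u'})|h|^2 .
\end{equation}
So the lemma applies to differences. By the Bochner formula it also applies to $h=\N u$ for smooth $u$, with $W=P_u+C(M)$.

A \emph{motion} is a pair $(\Phi,O)$ consisting of an isometry of $\R^m$ and an element of $O(n+2)$. It acts by $U\mapsto O\circ U\circ\Phi^{-1}$. Write $z=(x,y)\in\R^d\times\R^{m-d}$ and $r=|x|$, and call $\{r=0\}$ the \emph{axis}. We let $O(d)$ act by motions, on the first $d$ coordinates of both source and target.

For $d=n$ an invariant map has the form
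\[
U=\Big(\rho\,\frac xr,\ V\Big),\qquad w=(\rho,V)=w(r,y)\in S^2 .
\]
Put $k=n-1$ and $L=\del_r^2+\frac kr\del_r+\Delta_y$. Then $U$ is harmonic off the axis precisely when
\begin{equation}\label{reduced}
Lw+P_Uw=\frac{k\rho}{r^2}\,e_1,\qquad P_U=|\N w|^2+\frac{k\rho^2}{r^2}.
\end{equation}
The differential of $U$ has the singular value $|\rho|/r$ with multiplicity at least $n-1$, and at most two other nonzero singular values. Hence
\begin{equation}\label{beta}
|\rho|/r=\beta_U:=\text{the third largest singular value of }\N U .
\end{equation}

\subsection{A gradient estimate}

\begin{prop}\label{gradient}
Let $w$ be a smooth solution of \eqref{reduced} on $\{r>0\}$ with $\rho\ge0$, and suppose that
\[
a:=\sup\frac{r^2|\N w|^2}{(\rho+\frac25)^2}<\infty .
\]
\begin{enumerate}
\item If $w$ is independent of $y$, then $r|\N w|\le\rho$.
\item If $a\le5$, then $a\le\frac{24}5$.
\end{enumerate}
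\end{prop}

\begin{proof}
(1) Use the variable $s=\log r$. The two components of $V$ solve the same linear equation. Their Wronskian is a multiple of $e^{-(n-2)s}$ and is bounded, so it vanishes. After a rotation, $w=(\sin F,\cos F,0)$ with $0\le F\le\pi$ and
\begin{equation}\label{pendulum}
F_{ss}+(n-2)F_s=(n-1)\sin F\cos F .
\end{equation}
The bounded function $Z=F_s-\sin F$ satisfies
\[
Z_s+(n-2+\cos F)Z=(n-2)\sin F(\cos F-1)\le0 .
\]
If it were positive somewhere, it would be unbounded as $s\to-\infty$. Thus $F_s\le\sin F$. The same argument applies to $\pi-F$.

(2) By (1) we may assume $m>n$, so that $k\ge10$. Suppose $\frac{24}5<a\le5$. The equation is invariant under dilations and translations in $y$, which act transitively on $\{r>0\}$. Using interior estimates to pass to a limit, we may assume that the supremum is attained.

Put $q=r|\N w|$, $\mu=r\rho_r$ and $\omega=\rho+\frac25$. Differentiating \eqref{reduced} gives
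\[
\tfrac12L|\N w|^2=|\N^2w|^2-P_U|\N w|^2+\frac k{r^2}\big(|w_r|^2+|\N\rho|^2\big)-\frac{2k\rho\rho_r}{r^3}.
\]
The part of $\N^2w$ tangent to $S^2$ has norm at least $|\N|\N w||$. The normal part has squared norm $\sum\ip{\del_iw,\del_jw}^2\ge\frac12|\N w|^4$, because $\N w$ has rank at most two. Therefore
\[
\frac{r^2L|\N w|}{|\N w|}\ge-\frac{q^2}2-k\rho^2+\frac k{q^2}\big(r^2|w_r|^2-2\rho\mu\big).
\]
At the maximum point the left side is at most
\[
\frac{r^3L(\omega/r)}{\omega}=2-k+\frac{-q^2\rho+k\rho(1-\rho^2)-2\mu}{\omega}.
\]
Set $b=1-\rho/\omega\in[\frac27,1]$. The two inequalities combine to
\[
q^2\Big(\frac\rho\omega-\frac12\Big)+kb(1-\rho^2)+\frac k{q^2}\Big[r^2|w_r|^2-2\mu\Big(\rho-\frac{q^2}{k\omega}\Big)\Big]\le2 .
\]
Since $\mu^2\le(1-\rho^2)r^2|w_r|^2$, the bracket is at least $-(1-\rho^2)(\rho-\frac{q^2}{k\omega})^2$. Substituting $q^2=a\omega^2$, we obtain
\begin{equation}\label{contr}
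\frac{21}{50}\,a+(1-\rho^2)\Big[kb-\frac a2-\frac ka\Big(1-b-\frac ak\Big)^2\Big]\le2 .
\end{equation}
The bracket in \eqref{contr} is concave in $b$. At $b=1$ it is at least $k-3$, and at $b=\frac27$ it equals
\[
\frac{2k}7-\frac{25k}{49a}-\frac a2+\frac{10}7-\frac ak\ \ge\ \frac{5k-44}{28}>0 .
\]
It is therefore positive. As $\frac{21}{50}\cdot\frac{24}5>2$, this contradicts \eqref{contr}.
\end{proof}

\subsection{The family of models}

\begin{defn}\label{model}
A \emph{model} is a map $U:\R^m\to S^{n+1}$ with image in a closed hemisphere which, after a motion, is $O(n)$-invariant, is smooth and harmonic off the axis, and satisfies
\begin{equation}\label{bound}
\rho\ge0,\qquad r^2|\N w|^2\le\tfrac{24}5\big(\rho+\tfrac25\big)^2 .
\end{equation}
\end{defn}

The family of models is invariant under motions and dilations. It contains the constants, $C_n$, and $C_{n+1}$ if $m>n$. For $n\ge7$, equation \eqref{pendulum} has a solution $F(r)$, increasing from $0$ to $\pi/2$, for which the maps
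\begin{equation}\label{Ulambda}
U_\lambda=\Big(\sin F(r/\lambda)\,\frac xr,\ -\cos F(r/\lambda),\ 0\Big),\qquad\lambda>0,
\end{equation}
are smooth \cite{JK}. These are models by Proposition \ref{gradient}(1), and $U_\lambda\to C_n$ as $\lambda\to0$.

\begin{lemma}\label{props}
Put $\kappa_0=\frac{80}{81}$. There is $B_0=B_0(m,n)$ such that the following holds.
\begin{enumerate}
\item Every model $U$ is locally energy minimizing, and $P_U$ is $(\kappa_0,0)$-subcritical.
\item Every sequence of models subconverges to a model, in $W^{1,2}_{loc}$ and smoothly on the regular set of the limit.
\item At regular points of a nonconstant model, $\beta_U>0$ and $|\N^jU|\le B_0|\N U|^j$ for $j=2,3$. In particular $1/|\N U|$ extends to a Lipschitz function whose zero set is the singular set.
\item Suppose a model is invariant under the conjugate of $O(n)$ by some motion. Then it is smooth off the corresponding axis, and the corresponding map $w$ satisfies \eqref{bound} with $|\rho|$ in place of $\rho$.
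\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{bound} we have $r^2P_U\le n+9$. If $m=n$, Proposition \ref{gradient}(1) gives $r^2P_U\le n$. In both cases of \eqref{dim}, $r^2P_U\le\kappa_0(n-2)^2/4$, so Hardy's inequality in $x$ gives subcriticality. The map is weakly harmonic across the axis. If $U+h$ is a competitor with $h$ compactly supported, then $2\ip{U,h}=-|h|^2$, whence
\[
\int|\N(U+h)|^2-|\N U|^2=\int|\N h|^2-P_U|h|^2\ge0 .
\]

(2) If the axes leave every compact set, the bound on $r^2P_U$ gives a constant limit. Otherwise we may assume that the group actions converge. The same bound then gives smooth convergence off the limiting axis, and convergence in $W^{1,2}_{loc}$. Near the remaining regular points of the limit, use $\e$-regularity for minimizers \cite{SU}.

(3) If $\rho\equiv0$, then $V=e^{i\phi}$ with $\phi$ harmonic and $\int_{B_R}|\N\phi|^2\le CR^{m-2}$, so $U$ is constant. Otherwise $U^1=\rho x^1/r$ is superharmonic and positive on $\{x^1>0\}$. By \eqref{beta} and the Hopf lemma, $\beta_U>0$ at all regular points.

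Translate a given regular point to the origin. Dilate so that the largest $s$ with $|\N U|\le1/s$ on $B_s$ is $s=1$. By (2), limits of models normalized in this way are nonconstant models, regular in $B_1$. So $|\N U|(0)$ has a uniform positive lower bound, while the higher derivatives at $0$ are uniformly bounded.

(4) We may assume $U$ is nonconstant. Index the action in Definition \ref{model} by $1$ and the other action by $2$. Let $E_i\subset\R^{n+2}$ be the $n$-plane on which action $i$ is nontrivial. Since $E_1\cap E_2\ne0$, the groups $SO(E_1)$ and $SO(E_2)$ generate $SO(E_1+E_2)$. Hence some motion $(\Phi,O)$ fixing $U$ has $OE_1=E_2$. On the regular set,
\[
|\rho_i|=|\pi_{E_i}U|,\qquad r_i=|\rho_i|/\beta_U,\qquad r_i^2|\N w_i|^2=r_i^2P_U-k\rho_i^2 .
\]
Thus $\Phi$ carries these three functions for $i=1$ to those for $i=2$.
\end{proof}

For $d\ge8$ let $\gamma_d$ be the smaller root of $\gamma(d-2-\gamma)=d-1$. We will repeatedly use that
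\[
1<\gamma_d<2 .
\]

\begin{prop}\label{cones}
A nonconstant model which is homogeneous of degree zero equals $C_n$ or $C_{n+1}$, up to orthogonal transformations.
\end{prop}

\begin{proof}
The function $r=\rho/\beta_U$ is homogeneous of degree one, so the axis contains the origin. Since $\int_{S^{m-1}}P_UU=0$, any component $\ip{U,e}$ which does not change sign vanishes identically. By the hemisphere condition and $\rho>0$, we may therefore write $w=(\cos\theta,\sin\theta,0)$, with $|\theta|<\pi/2$ and
\[
\Delta\theta+kr^{-2}\sin\theta\cos\theta=0 .
\]

Each nonzero derivative $\del_e\theta$, $e\in\R^{m-n}$, is homogeneous of degree $-1$. It restricts to a $W^{1,2}$ eigenfunction of
\[
H=-\Delta_{S^{m-1}}-kr^{-2}\cos2\theta
\]
with eigenvalue $-(m-3)$. We compare $H$, on $O(n)$-invariant functions, with $H_0=-\Delta_{S^{m-1}}-kr^{-2}\le H$. Separation of variables shows that the eigenfunctions of $H_0$ are $r^{-\gamma_n}$ times homogeneous polynomials in $(r,y)$, even in $r$. Those of degree $j$ have eigenvalue $\nu(\nu+m-2)$, where $\nu=j-\gamma_n$. As $1-\gamma_n>-1$, the second eigenvalue of $H_0$, and hence of $H$, exceeds $-(m-3)$. So every $\del_e\theta$ is a multiple of the positive ground state of $H$.

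If all these derivatives vanish, then $\theta=0$ and $U=C_n$. Otherwise, after a rotation, $\theta$ depends only on $s$, where $y^1=r\sinh s$, and
\[
\theta'>0,\qquad\theta''-(n-2)\tanh s\ \theta'+g(\theta)\theta=0,\qquad g(\theta)=k\,\frac{\sin2\theta}{2\theta}.
\]
The function $\theta$ changes sign at some $s_0$, which we may take to be nonnegative, and it tends to $\pm\pi/2$ at $\pm\infty$.

Suppose $\phi_1,\phi_2$ increase from $0$ to $\pi/2$ on $[0,\infty)$ and solve $\phi_i''-b_i\phi_i'+g(\phi_i)\phi_i=0$ with $b_1\ge b_2$. Their Wronskian $Z=\phi_1'\phi_2-\phi_1\phi_2'$ satisfies $Z(0)=0$ and
\[
Z'-b_1Z=(b_1-b_2)\phi_1\phi_2'+\big(g(\phi_2)-g(\phi_1)\big)\phi_1\phi_2 .
\]
The function $g$ is decreasing. So if $\phi_1>\phi_2$ just to the right of $0$, the ratio $\phi_1/\phi_2$ increases forever. This is impossible, since the ratio tends to $1$.

Take $\phi_1(s)=\theta(s_0+s)$ and $\phi_2(s)=-\theta(s_0-s)$. They have the same initial slope, and $s_0>0$ would give $\phi_1''(0)>0>\phi_2''(0)$. Hence $s_0=0$. Now compare $\theta$ with the solution $\arcsin\tanh s$. The initial slopes must agree, so the two coincide and $U=C_{n+1}$.
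\end{proof}

\section{Canonical maps and the Hardy inequality}\label{s:hardy}

Here we show that maps resembling models at all small scales inherit subcriticality, and we describe limits of flows of such maps.

\subsection{The Hardy inequality}
For a map $f$ on $M$ put $f_{p,s}(z)=f(\exp_p(sz))$. Let $B=2B_0$.

\begin{defn}\label{canonical}
A smooth map $f:M\to S^{n+1}$ is \emph{$(\delta,\ell)$-canonical} if, with $\sigma=\min\{|\N f|^{-1},\ell\}$,
\begin{enumerate}
\item[(a)] for all $p\in M$ and $s\le\ell$, the distance in $L^2(B_1)$ from $f_{p,s}$ to the family of models is at most $\delta$;
\item[(b)] $\sigma^j|\N^jf|\le B$ for $j=2,3$.
\end{enumerate}
\end{defn}

Condition (b) implies $|\N\sigma|\le B$. Along a flow of canonical maps it also implies $|\del_t\sigma^2|\le C(m,n)$.

\begin{prop}\label{hardy}
There are $\kappa<1$, $K$ and $\delta_0>0$ depending on $m,n$, and $\ell_0>0$ depending also on $M$, with the following property. If $f$ is $(\delta_0,\ell)$-canonical and $\ell\le\ell_0$, then $P_f$ is $(\kappa,K\ell^{-2})$-subcritical.
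\end{prop}

\begin{proof}
Fix $\kappa_1\in(\kappa_0,1)$ and a large number $N$. Choose $\phi\in C^\infty_c(-1,1)$ with $\sum_{j\in\mathbb Z}\phi(\cdot-j)^2=1$, and set
\[
\phi_j=\phi(N^{-1}\log\sigma-j),\qquad s_j=e^{N(j+2)}.
\]
On the support of $\phi_j$ we have $e^{-3N}s_j\le\sigma\le e^{-N}s_j$. If $s_j\le\ell$, subdivide $\phi_j$ further, multiplying it by functions $\psi$ supported in balls of radius $s_j/2$ with $\sum\psi^2=1$ and $\sum|\N\psi|^2\le Cs_j^{-2}$. This yields Lipschitz functions $\chi$ with
\[
\sum\chi^2=1,\qquad\sum|\N\chi|^2\le CN^{-2}\sigma^{-2}\le CN^{-2}(P_f+\ell^{-2}),
\]
where $C$ does not depend on $N$.

On the support of a piece with $s_j>\ell$ we have $P_f\le e^{6N}\ell^{-2}$. For the other pieces we claim that, if $\delta_0$ and $\ell_0$ are small in terms of $N$,
\[
\int P_f(\chi\zeta)^2\le\kappa_1\int|\N(\chi\zeta)|^2 .
\]
Otherwise rescale a sequence of counterexamples by $s_j$. By (a) and Lemma \ref{props}(2), the maps subconverge in $L^2(B_1)$ to a model $U$. The rescaled $\sigma$ is at least $e^{-3N}$ on the support of $\chi$, so by (b) the convergence is $C^1$ there. Thus $P_f\le P_U+o(1)$ on these supports. Lemma \ref{props}(1) and the Poincar\'e inequality give a contradiction.

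Since $\sum|\N(\chi\zeta)|^2=|\N\zeta|^2+\zeta^2\sum|\N\chi|^2$, summing over all pieces gives
\[
(1-CN^{-2})\int P_f\zeta^2\le\kappa_1\int|\N\zeta|^2+C(N)\ell^{-2}\int\zeta^2 .
\]
Choose $N$ with $1-CN^{-2}>\kappa_1$.
\end{proof}

\subsection{Limits of canonical flows}\label{ss:limits}
Let $Q_R=B_R\times(-R^2,0]$ and $\|h\|_R^2=R^{-m-2}\int_{Q_R}|h|^2$.

Suppose $u_i$ are smooth flows on $M\times[0,t_i]$ into the closed upper hemisphere, whose slices are $(\delta,\ell_i)$-canonical with $\delta\le\delta_0$ and $\ell_i\le\ell_0$. Rescale parabolically about $(p_i,t_i)$ by $s_i\le\ell_i$, where $s_i\to0$. After passing to a subsequence, the rescaled functions $\sigma$ converge locally uniformly to a function $\sigma$ with values in $[0,\infty]$. On $\{\sigma>0\}$ the flows converge to a solution $u$, smoothly after the initial time and in $C^2$ in space up to it.

Proposition \ref{hardy} bounds $\sigma^{-2}$ in $L^1_{loc}$ on each slice. So $\{\sigma=0\}$ is null in each slice, and the slices converge in $L^2_{loc}$. Subcriticality passes to the limit by Fatou's lemma. Lemma \ref{energy} with $h=\N u_i$ bounds $\N^2u_i$ and $P_{u_i}$ in $L^2_{loc}$ after the initial time, so $u$ is a strong solution. If $t_i/s_i^2\to\infty$ and $\ell_i/s_i\to\infty$, then $u$ belongs to the following class, with $C_0$ depending only on $m,n$.

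\begin{defn}\label{ancient}
For $0\le\delta\le\delta_0$, let $\cA_\delta$ be the set of strong solutions on $\R^m\times(-\infty,0]$, with image in a closed hemisphere, such that
\begin{enumerate}
\item $\sigma=1/|\N u|$ is a continuous function into $[0,\infty]$, and on $\{\sigma>0\}$ the map $u$ is smooth, with $|\N^ju|\le B|\N u|^j$ for $j=2,3$;
\item $P_u=\sigma^{-2}$ is $(\kappa,0)$-subcritical at each time;
\item $\|\del_tu\|_R+\|\N^2u\|_R\le C_0R^{-2}$ for all $R$, and likewise about every center;
\item each map $u(z_0+s\,\cdot,t)$ is within $\delta$ of a model in $L^2(B_1)$.
\end{enumerate}
\end{defn}

This class is invariant under motions, parabolic dilations and backward time shifts, and it is compact for the convergence just described. Members of $\cA_0$ have harmonic slices, so they are static models.

\section{Rigidity of ancient solutions}\label{s:rigid}

This section contains the proof of Theorem \ref{liouville}. We show that a solution in $\cA_\delta$ is near a cone at large scales, and that it inherits from the cone first its invariance in time and then its rotational symmetry.

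\subsection{Jacobi fields on the cones}
Let $d\in\{n,n+1\}$, $d\le m$. The linearization of \eqref{flow} at $C_d$ is
\begin{equation}\label{jacobi}
\del_th=h_{rr}+\frac{d-1}rh_r+\Delta_yh-\frac1{r^2}Jh,
\end{equation}
where $J$ is the Jacobi operator of the totally geodesic inclusion $S^{d-1}\subset S^{n+1}$. On normal fields $J=-\Delta-(d-1)$. On tangent fields it is the Hodge Laplacian minus $2(d-2)$ \cite{Sm}. Its nonpositive eigenvalues are therefore
\begin{itemize}
\item $-(d-1)$, for the constant normal fields;
\item $-(d-3)$, for the conformal fields $r\del_eC_d$, $e\in\R^d$;
\item $0$, for the fields $\Omega C_d$, $\Omega\in\mathfrak{so}(n+2)$.
\end{itemize}
Let $\Pi$ denote the averaging of $\R^{n+2}$-valued maps over $O(d)$.

\begin{lemma}\label{linear}
Let $u_i,u_i'\in\cA_{\delta_0}$ converge to $C_d$, and suppose that $h_i=(u_i-u_i')/\e_i$ is bounded in $L^2(Q_{2R})$. Then a subsequence converges strongly in $L^2(Q_R)$ to a solution $h$ of \eqref{jacobi}, and
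\[
\|\N h\|_R+\|h/r\|_R\le CR^{-1}\limsup\|h_i\|_{2R}.
\]
The same holds for $h_i=(u_i-\Pi u_i)/\e_i$.
\end{lemma}

\begin{proof}
By \eqref{diff} and Lemma \ref{energy},
\begin{equation}\label{cacc}
\int_{Q_R}|\N h_i|^2+P_{u_i}|h_i|^2\le CR^{-2}\int_{Q_{2R}}|h_i|^2 .
\end{equation}
Off the axis, parabolic estimates give smooth subconvergence to a solution of \eqref{jacobi}. The limit is tangent to the sphere because $\ip{h_i,u_i+u_i'}=0$. For each $\eta>0$ and all large $i$ we have $P_{u_i}\ge\eta^{-2}$ on $Q_R\cap\{r<\eta\}$, by the convergence of $\sigma$. So by \eqref{cacc} no $L^2$ mass concentrates on the axis.

For the last assertion, note that $u_i-\Pi u_i$ is the average of $u_i-gu_i$ over $g\in O(d)$, and that $\|u_i-gu_i\|_{2R}\le2\|u_i-\Pi u_i\|_{2R}$. All the estimates above are uniform in $g$.
\end{proof}

\begin{lemma}\label{decay}
There are $C,\alpha>0$ with the following property. Let $h$ be a static solution of \eqref{jacobi} on $B_1$ with $\Pi h=0$ and $\|\N h\|_1+\|h/r\|_1\le1$. Then there is an infinitesimal motion $\xi$ such that
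\[
\|h-\xi C_d\|_\vartheta\le C\vartheta^\alpha\qquad\text{for }0<\vartheta\le\tfrac14 .
\]
\end{lemma}

\begin{proof}
Decompose $h$ into eigenspaces of $J$. The lowest does not occur, because $\Pi h=0$.

The coefficient of a conformal field has the form $v(r,y)/r$, where $v$ is a finite energy harmonic function on $\R^{d-2}\times\R^{m-d}$, radial in the first factor. Hence $v=v(0)+b\cdot y+O(|z|^2)$. The first two terms contribute $(v(0)+b\cdot y)\del_eC_d$, which is generated by a translation and a rotation of the source.

The coefficient of $\Omega C_d$ is harmonic on $B_1$, so it is a constant plus $O(|z|)$. The constant corresponds to a rotation of the target.

Let $H(r,y)$ be the $L^2(S^{d-1})$ norm of the remaining part, and let $\mu$ be the least positive eigenvalue of $J$. Then $\Delta H\ge\mu r^{-2}H$ weakly on $B_1$, so $H\le C$ on $B_{1/2}$. For small $\alpha,c>0$ the function $r^\alpha+c|y|^2$ satisfies the reverse inequality. The maximum principle gives $H\le C(r^\alpha+c|y|^2)$ on $B_{1/2}$.
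\end{proof}

\subsection{Proof of Theorem \ref{liouville}}
Let $u_i\in\cA_{\delta_i}$ be nonconstant, with $\delta_i\to0$. We must show that $u_i$ is a static model for large $i$.

\medskip\noindent\textbf{Step 1: large scales.}
By subcriticality, the Gaussian densities of $u_i$ are bounded. The monotonicity formula then shows that every blowdown of $u_i$ about $(0,0)$ is self similar. Every blowdown also has $\sigma(0,0)=0$. As $i\to\infty$, blowdowns subconverge to members of $\cA_0$ with these two properties, that is, to nonconstant homogeneous models.

By Proposition \ref{cones} and compactness, there are $R_i$ with the following property. For any $R_i'\ge R_i$, the rescalings of $u_i$ by $R_i'$ subconverge to $C_d$, up to orthogonal transformations. By continuity in the scale, and after passing to a subsequence, $d\in\{n,n+1\}$ is independent of all choices.

\medskip\noindent\textbf{Step 2: $u_i$ is static.}
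Suppose that $g_i(t)=u_i(t)-u_i(t-\tau_i)$ is not identically zero, for some $\tau_i>0$ and infinitely many $i$. Write $\gamma=\gamma_d$ and fix $\gamma'\in(\gamma,2)$. Enlarge $R_i$ so that $\|g_i\|_{R_i}>0$ and $R_i^2\ge i\tau_i$.

For $R\ge R_i$ we have $\|g_i\|_R\le C\tau_iR^{-2}$. So $R^{\gamma'}\|g_i\|_R$ attains its maximum on $[R_i,\infty)$ at some $R_i'$. Rescale by $R_i'$ and normalize. Lemma \ref{linear} produces an ancient solution of \eqref{jacobi} with
\[
\|h\|_1=1,\qquad\|h\|_R+R\|\N h\|_R+R\|h/r\|_R\le CR^{-\gamma'}\quad(R\ge1).
\]
Its norm is a weak subsolution of $\del_t-\Delta-(d-1)r^{-2}$. The function
\[
\Psi=r^{-\gamma}(1-t)^{\gamma-m/2}\exp\Big(-\frac{|z|^2}{4(1-t)}\Big)
\]
solves the adjoint equation. Since $2\gamma+2<d$, both $\Psi/r$ and $\N\Psi$ are square integrable, and $\Psi$ is an admissible test function. Thus $\int|h|\Psi\,dz$ is nonincreasing in $t$. By the Cauchy--Schwarz inequality, its average over $[-2R^2,-R^2]$ is at most $CR^{\gamma-\gamma'}$. Letting $R\to\infty$ gives $h=0$, a contradiction.

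\medskip\noindent\textbf{Step 3: $u_i$ is equivariant.}
Fix a small $\eta>0$. For $R\ge R_i$ and large $i$ define
\[
A_i(R)=\min\big\{\|u_i-\mathfrak g\Pi\mathfrak g^{-1}u_i\|_R\ :\ \mathfrak g\text{ a motion},\ \|u_i-\mathfrak gC_d\|_R\le\eta\big\}.
\]
The axes of admissible motions meet $B_{R/10}$, and $A_i(R)\to0$ uniformly in $R$ by Step 1. We claim that there is $\vartheta\in(0,1)$ such that, for large $i$,
\begin{equation}\label{improve}
A_i(\vartheta R)\le\tfrac12A_i(R)\qquad\text{whenever }\vartheta R\ge R_i .
\end{equation}

Consider a sequence of scales violating \eqref{improve}, and rescale to $R=1$. Then $\e_i=A_i(1)$ is positive and tends to zero. The maps $u_i$ converge to a copy $C'$ of $C_d$. The minimizing group actions converge to an action fixing $C'$, which we may take to be standard. As $C'$ is $\eta$-close to $C_d$ and its axis is $O(d)$-invariant, the two axes agree, and then $C'=C_d$.

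After applying motions which tend to the identity, we thus have $u_i\to C_d$ and $\|u_i-\Pi u_i\|_{1/2}\le C\e_i$. By Lemma \ref{linear}, $(u_i-\Pi u_i)/\e_i$ converges in $L^2(B_{1/4})$ to a static Jacobi field $h$ with $\Pi h=0$. Take $\xi$ from Lemma \ref{decay}, and put $\tilde u_i=\exp(-\e_i\xi)u_i$. Since $u_i\to C_d$ in $W^{1,2}_{loc}$, we have $(\tilde u_i-u_i)/\e_i\to-\xi C_d$ in $L^2_{loc}$. Therefore
\[
\limsup\frac{A_i(\vartheta)}{\e_i}\le C\lim\frac{\|(1-\Pi)\tilde u_i\|_{2\vartheta}}{\e_i}=C\|(1-\Pi)(h-\xi C_d)\|_{2\vartheta}\le C\vartheta^\alpha .
\]
The constant is independent of $\vartheta$, so for small $\vartheta$ this proves the claim.

Since $A_i$ is bounded, iterating \eqref{improve} from infinity gives $A_i(R_i)=0$. So after a motion $u_i$ is $O(d)$-invariant on a ball. The function $\sigma$ is Lipschitz with $\sigma^{-2}\in L^1_{loc}$, so the singular set of $u_i$ is $\mathcal H^{m-1}$-null. Hence $u_i-gu_i$ is real analytic on a connected dense open set, for each $g\in O(d)$. It follows that $u_i$ is $O(d)$-invariant on $\R^m$. In particular it is $O(n)$-invariant.

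\medskip\noindent\textbf{Step 4: $u_i$ is a model.}
Let $r,\rho,w$ refer to this action of $O(n)$. For large $i$, the map $u_i$ is smooth off the axis and satisfies
\[
r^2|\N w|^2\le5\big(|\rho|+\tfrac25\big)^2 .
\]
Otherwise we could translate and dilate the offending points to $(r,y)=(1,0)$. The limit would be an $O(n)$-invariant model, contradicting Lemma \ref{props}(4).

Also $\rho\ne0$ off the axis for large $i$. Otherwise, centering at zeros of $\rho$ and rescaling so that $\sigma=1$ there, we would obtain by \eqref{beta} a nonconstant model with $\beta_U=0$ at a regular point.

So we may assume $\rho>0$. Proposition \ref{gradient}(2) now gives \eqref{bound}, and the proof is complete. \qed

\section{Dimensional augmentation}\label{s:aug}

We now derive estimates for the lifted flows which are uniform in $\e$, and deduce the main results. Fix $\delta\in(0,\delta_0]$ as in Theorem \ref{liouville}.

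\subsection{Persistence of the canonical structure}

\begin{defn}\label{tame}
A sequence of sets $\cD_i$ of smooth maps from $M$ to the closed upper hemisphere is \emph{tame} if the following holds. Whenever $i_j\to\infty$, $f_j\in\cD_{i_j}$, $p_j\in M$ and $s_j\to0$, a subsequence of $g_j=(f_j)_{p_j,s_j}$ converges to a model $U$ in $C^4_{loc}$ on its regular set, and $1/|\N g_j|\to1/|\N U|$ locally uniformly as functions into $[0,\infty]$.
\end{defn}

\begin{prop}\label{persist}
If $(\cD_i)$ is tame, there are $\ell\in(0,\ell_0]$ and $i_0$ such that every smooth flow starting in $\bigcup_{i\ge i_0}\cD_i$ is $(\delta,\ell)$-canonical at all times $t\le\ell^2$ at which it exists.
\end{prop}

\begin{proof}
Otherwise there are counterexamples $u_j$ with $i_j\to\infty$ and $\ell_j\to0$. By tameness and Lemma \ref{props}(3), the initial maps satisfy (a) and (b) strictly for large $j$. Strict inequalities persist for a short time along a smooth flow. So there is $t_j\le\ell_j^2$ such that $u_j$ is canonical on $[0,t_j]$ and one of the inequalities is an equality at some $(p_j,t_j)$. In case (a) let $s_j$ be the scale at which equality holds. In case (b) let $s_j=\sigma(p_j,t_j)$.

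Let $u$ be a limit of the rescalings, as in \S\ref{ss:limits}. We claim that its final slice is a model. If $t_j/s_j^2\to\infty$, then also $\ell_j/s_j\to\infty$. Thus $u\in\cA_\delta$, and Theorem \ref{liouville} applies. If $t_j/s_j^2$ is bounded, then by tameness $u$ starts from a model $U$, attained in $L^2_{loc}$. Apply Lemma \ref{energy} to $u-U$ with $\zeta=e^{-|z|}$. Gronwall's inequality gives $u\equiv U$, which proves the claim.

Equality in (a) now contradicts the convergence of the final slices in $L^2(B_1)$. In case (b), the gradients are bounded on a fixed backward neighborhood of the origin. The initial data are bounded in $C^4$ there, if this neighborhood meets the initial slice. So the final slices converge in $C^3$ near the origin. This contradicts Lemma \ref{props}(3), since $B>B_0$.
\end{proof}

\begin{cor}\label{limit}
Let $(\cD_i)$ be tame. Suppose that $f_j\in\bigcup_{i\ge i_0}\cD_i$ take values in the open upper hemisphere, and that $f_j\to f$ in $L^2(M)$. Then the flows $u_j$ starting at $f_j$ converge in $C([0,\ell^2];L^2)$ to a map $u$, which is a strong solution for $t>0$. Moreover:
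\begin{enumerate}
\item Any two such limits satisfy $\|u(t)-u'(t)\|_{L^2}\le C\|f-f'\|_{L^2}$. In particular $u$ depends only on $f$.
\item If $\ip{f,e}\ge0$ for some $e\in\R^{n+2}$, then $\ip{u,e}\ge0$. In particular, if $f$ takes values in $S^n$, so does $u$.
\item Along a subsequence, the functions $\sigma$ of $u_j$ converge uniformly to a function $\sigma$, and $u_j\to u$ smoothly on $\{\sigma>0,\ t>0\}$.
\item Every limit of rescalings of $u$, at scales tending to zero and at times bounded away from zero, is a static model.
\end{enumerate}
\end{cor}

\begin{proof}
The flows $u_j$ exist for all time. By Propositions \ref{persist} and \ref{hardy}, $P_{u_j}$ is $(\kappa,K\ell^{-2})$-subcritical on $[0,\ell^2]$. Thus \eqref{diff} and Lemma \ref{energy} with $\zeta=1$ give convergence and (1).

Each component $h=\ip{u_j,e}$ solves $\del_th=\Delta h+P_{u_j}h$. Its negative part therefore satisfies
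\[
\frac12\frac d{dt}\int h_-^2=\int-|\N h_-|^2+P_{u_j}h_-^2\le K\ell^{-2}\int h_-^2 .
\]
This gives (2), where for the last sentence we take $e=\pm e_{n+2}$.

The discussion in \S\ref{ss:limits} applies also without rescaling, and gives (3) and the regularity of $u$. By a diagonal argument, the limits in (4) are limits of rescalings of the $u_j$. They lie in $\cA_\delta$, so Theorem \ref{liouville} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continue}]
The sets $\cD_i=\{u(t)^\e:t>T-1/i,\ 0<\e<1/i\}$ form a tame sequence. Since $\del_tu\in L^2(M\times[0,T))$, the maps $u(t)$ converge in $L^2$ as $t\to T$. Apply Corollary \ref{limit} and take $\eta=\ell^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\leavevmode

\medskip\noindent\textbf{Step 1: the initial data.}
By the Pontryagin construction \cite{Mi}, the given class corresponds to a framed closed submanifold $Z\subset M$ of codimension $n$. An orthonormal framing identifies a tube about $Z$ with $B^n_{3r_0}\times Z$. Let $x$ be the normal coordinate and $r=|x|$. Let $\chi(r)\in[0,1]$ be a cutoff function, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. With $F$ as in \eqref{Ulambda}, set
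\[
f_\lambda=\Big(\sin\Theta_\lambda\,\frac xr,\ \cos\Theta_\lambda,\ 0\Big),\qquad\Theta_\lambda=\chi(r)\big(\pi-F(r/\lambda)\big),
\]
and $f_\lambda=e_{n+1}$ outside the tube. The regular value $-e_{n+1}$ has preimage $Z$ with its framing, so $f_\lambda$ lies in the given class. As $\lambda\to0$, these maps converge smoothly away from $Z$ to a map $f_0$ with $\Theta_0=\chi\pi/2$. In particular
\begin{equation}\label{sign}
f_0^{n+1}\ge0,\qquad f_0^{n+1}\not\equiv0 .
\end{equation}

Let $\cD_i$ be the set of smooth maps into the closed upper hemisphere at $C^4$ distance less than $1/i$ from $f_{1/i}$. We check that this sequence is tame. The perturbation disappears under rescaling, so it suffices to consider $f_{\lambda_j}$ with $\lambda_j\to0$. If $\max\{\operatorname{dist}(p_j,Z),\lambda_j\}/s_j\to\infty$, the rescalings converge smoothly to a constant. Otherwise, since $f_\lambda=U_\lambda$ for $r\le r_0$, they subconverge to a copy of some $U_\mu$ or of $C_n$. The reciprocal gradients converge as well, because $1/|\N U_\mu|$ is comparable to $r+\mu$.

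Let $\ell$ be given by Proposition \ref{persist}.

\medskip\noindent\textbf{Step 2: the flows enter a hemisphere.}
We claim that for large $i$, every flow starting from a map in $\cD_i$ with values in the open upper hemisphere satisfies
\begin{equation}\label{enter}
\sigma\ge1/i\quad\text{and}\quad u^{n+1}\ge1/i\qquad\text{at time }\ell^2 .
\end{equation}
Take a sequence of such flows with $i\to\infty$. Their initial maps converge to $f_0$ in $L^2$, so Corollary \ref{limit} gives a limit $u$. By \eqref{sign} and part (2) of the corollary, $u^{n+1}\ge0$. Thus $u^{n+1}$ is a supersolution of the heat equation with nonzero initial data, and $u^{n+1}\ge c>0$ on $M\times[\ell^2/2,\ell^2]$.

Suppose that $\sigma(p,\ell^2)=0$ for some $p$. A blowup at this point is a nonconstant model with $U^{n+1}\ge c$. Its tangent cone at infinity is a nonconstant homogeneous model with the same bound, which contradicts Proposition \ref{cones}. So $\sigma>0$ at time $\ell^2$, and the convergence is smooth there. This proves \eqref{enter}.

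Fix a large $i$, and let $\cU$ be the set of maps in $\cD_i$ with values in $S^n$. It is open and lies in the given class.

\medskip\noindent\textbf{Step 3: proof of (1) and (2).}
Let $f\in\cU$. Any approximating sequence as in (2), and in particular $f^\e$, eventually lies in $\cD_i$. Corollary \ref{limit} gives a limit $u:M\times[0,\ell^2]\to S^n$ which is independent of the sequence and has Lipschitz dependence on $f$. It agrees with the classical solution as long as the latter exists.

By \eqref{enter} the convergence is smooth at time $\ell^2$. The slices at that time lie in $\{u^{n+1}\ge1/i\}$ and form a precompact subset of $C^\infty$. We continue $u$ by the classical flow in the hemisphere $\{u^{n+1}>0\}$, which exists for all time and converges to a constant. Continuous dependence for smooth solutions extends the convergence and the Lipschitz estimate to every bounded time interval.

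The singular set $\Sigma=\{\sigma=0\}$ is a compact subset of $M\times(0,\ell^2)$. The singular set of a model lies in its axis. So by Corollary \ref{limit}(4), the intersection of a slice of $\Sigma$ with any ball of radius $s$ lies within distance $o(s)$ of an $(m-n)$-plane in normal coordinates, uniformly in the center. Iterated covering bounds its Hausdorff dimension by $m-n$.

\medskip\noindent\textbf{Step 4: proof of (3) and (4).}
A tangent flow at a point of $\Sigma$ is a static model by Corollary \ref{limit}(4). It is singular at the origin, and it is self similar by the monotonicity formula. Proposition \ref{cones} gives (3).

If the class is nontrivial, then $\Sigma\ne\emptyset$, since $u$ converges to a constant. Let $T$ be the first singular time and let $(p,T)\in\Sigma$. Every tangent flow at $(p,T)$ has $\sigma(0,-1)=0$. Hence $\sigma(p,t)=o(\sqrt{T-t})$, which is the type II assertion.

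Finally, suppose that $C_{n+1}$ occurred at $(p,T)$. For some $t<T$, the smooth map $u(t)$ would have degree $\pm1$ on a small $n$-sphere linking the axis of this cone. That is impossible, because the sphere bounds a disc. \qed

\subsection{Remarks on the hypotheses}
The bound $n\ge11$ is used only to obtain subcriticality from Proposition \ref{gradient}(2), and we do not expect it to be sharp. The rest of the argument needs $\gamma_n<2$, that is $n\ge8$. For $n=7$ one has $\gamma_7=2$, and Step 2 in the proof of Theorem \ref{liouville} breaks down. For $3\le n\le6$ the energy density of $C_n$ violates Hardy's inequality.

The uniqueness in Theorem \ref{main} is uniqueness of the limit of hemisphere flows. We do not claim uniqueness among all weak solutions. Nor do we claim that $\cU$ is dense. Whether dimensional augmentation converges for generic initial data remains open.

\end{document}
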